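# FINITE-DIMENSIONAL IRREDUCIBLE REPRESENTATIONS OF TWISTED YANGIANS FOR ALL SYMMETRIC PAIRS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every involution of a complex simple Lie algebra $\mathfrak g$ gives rise to a twisted Yangian, which is a coideal subalgebra of $\mathrm Y(\mathfrak g)$. We classify its finite-dimensional irreducible representations for every $\mathfrak g$ and every involution. This covers the cases of types BI, CII and DI left open by Guay, Regelskis and Wendlandt, and all exceptional types. The parameters are monic polynomials and at most one complex number. They are subject to at most one further condition, which we write down explicitly. The proof is a reduction to rank one, combined with a rule for the change of highest weight under reflection in a noncompact simple root.

## 0. Introduction

Let $\theta$ be an involution of a complex simple Lie algebra $\mathfrak g$, with fixed subalgebra $\mathfrak k$. A twisted Yangian of $(\mathfrak g,\mathfrak k)$ is a coideal subalgebra of the Yangian $\mathrm Y(\mathfrak g)$ that deforms the enveloping algebra of the twisted current algebra $\mathfrak g[t]^\theta$. Olshanski [O] found the first examples, of types AI and AII. The other classical types were constructed in [MR] and [GR], and generators for an arbitrary pair were proposed by MacKay [Ma]. Lu [L] recently proved that twisted Yangians exist for all pairs and are unique up to isomorphism.

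Drinfeld [D] parameterized the finite-dimensional irreducible representations of $\mathrm Y(\mathfrak g)$ by monic polynomials. The twisted problem was solved by Molev [M1] in types AI and AII, and by Molev and Ragoucy [MR] in type AIII. Guay, Regelskis and Wendlandt solved it for CI, DIII and the identity involutions of types B, C, D in [GRW1], and for $(\mathfrak{so}_N,\mathfrak{so}_{N-2}\oplus\mathfrak{so}_2)$ and $(\mathfrak{so}_{2n+1},\mathfrak{so}_{2n})$ in [GRW2].

For the other equal rank pairs of types BI, CII and DI, the paper [GRW2] gives necessary conditions and points out that they are not sufficient. A solution in type CII is announced there, but we are not aware that it has appeared. In the orthogonal case that paper leaves open even the finite-dimensionality of certain modules of spinor type. It does not treat the pairs $(\mathfrak{so}_{2n},\mathfrak{so}_{2p+1}\oplus\mathfrak{so}_{2n-2p-1})$, and we know of no classification in any exceptional type.

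Here we solve the problem for all pairs; see Theorem 5.3 and Corollary 5.4. Each node of the Dynkin diagram imposes a condition of rank one on the highest weight. These conditions suffice unless $\mathfrak k$ has a simple root $\beta$ that is not the restriction of a simple root of $\mathfrak g$. With a suitable Borel subalgebra there is at most one such $\beta$, and it imposes one more condition. That condition has one of only five forms.

Section 1 collects the results that we quote. In Section 2 we identify the rank one subquotients of a twisted Yangian, using only the coideal property and the elements of degree one. Highest weight modules are introduced in Section 3, and the reflection rule is proved in Section 4. Section 5 contains the classification, and Section 6 makes the extra condition explicit. We do not compute characters or dimensions.

The rank one theory is due to Tarasov, Drinfeld and Molev, and we take it from [M1]. Our reflections extend the operation $\mu\mapsto\mu^\sharp$ of [M1, Section 5]; an automorphism plays a similar part for $(\mathfrak{so}_{2n+1},\mathfrak{so}_{2n})$ in [GRW2]. They are analogues of the odd reflections for super Yangians [M2]. The closest precedent for our proof of sufficiency is the work of Huang and Lu [HL] on orthosymplectic super Yangians. They also reach a missing simple root by reflections and then use local nilpotence instead of constructing the modules.

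## 1. Definitions and preliminary results

Fix a Cartan subalgebra $\mathfrak h\subset\mathfrak g$, simple roots $\alpha_i$ ($i\in I$), and an invariant form identifying $\mathfrak h$ with $\mathfrak h^*$. Put $d_i=(\alpha_i,\alpha_i)/2>0$ and $a_{ij}=(\alpha_i,\alpha_j)/d_i$. Rescaling the form only rescales the variable $u$ below. We write $\mathbb Z_+=\{0,1,2,\dots\}$.

We recall standard facts about $\mathrm Y=\mathrm Y(\mathfrak g)$; see [D], [GT] and [HZ, Section 2]. It has generators $x^\pm_{i,r},\xi_{i,r}$ and a triangular decomposition $\mathrm Y^-\otimes\mathrm Y^0\otimes\mathrm Y^+$, where $\mathrm Y^0$ is the polynomial algebra in the $\xi_{i,r}$. Let $\pi:\mathrm Y\to\mathrm Y^0$ be the corresponding projection. Giving the generators degree $r$ defines a filtration $F_r$, with $F_0\mathrm Y=\mathrm U(\mathfrak g)$ and $\operatorname{gr}\mathrm Y=\mathrm U(\mathfrak g[t])$. The leading term of an element will be called its *symbol*.

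There is a $\mathfrak g$-equivariant map $J:\mathfrak g\to F_1\mathrm Y$ such that $J(x)$ has symbol $xt$ and
$$\Delta J(x)=J(x)\otimes1+1\otimes J(x)+\tfrac12[x\otimes1,\Omega],\tag{1.1}$$
where $\Omega$ is the Casimir tensor. Set $\xi_i(u)=1+\sum_r\xi_{i,r}u^{-r-1}$ and $\eta_i(u)=\log\xi_i(u)$. Then
$$\Delta\xi_{i,1}=\xi_{i,1}\otimes1+1\otimes\xi_{i,1}+\xi_{i,0}\otimes\xi_{i,0}-\sum_{\alpha>0}(\alpha,\alpha_i)\,x_\alpha^-\otimes x_\alpha^+,\tag{1.2}$$
$$(\pi\otimes\pi)\Delta\xi_i(u)=\xi_i(u)\otimes\xi_i(u),\tag{1.3}$$
$$[\eta_j(u),x^\pm_{i,r}]=\pm\log\frac{u-\mathsf s+(\alpha_i,\alpha_j)/2}{u-\mathsf s-(\alpha_i,\alpha_j)/2}\;x^\pm_{i,r},\tag{1.4}$$
where $\mathsf s$ raises the index $r$ by one. Automorphisms of $\mathfrak g$ extend to Hopf automorphisms of $\mathrm Y$ commuting with $J$. There are also the Hopf automorphisms $J(x)\mapsto J(x)+ax$, $\xi_i(u)\mapsto\xi_i(u-a)$, called *shifts*.

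For a monic polynomial $P$ put
$$[P]_d=\frac{P(u+d/2)}{P(u-d/2)}.$$
Let $L(\Psi)$ be the irreducible highest weight $\mathrm Y$-module on whose highest vector $\xi_i(u)$ acts by $\Psi_i(u)$. It is finite-dimensional if $\Psi_i=[Q_i]_{d_i}$ for monic polynomials $Q_i$ [D]. Its weight spaces are finite-dimensional if all $\Psi_i$ are rational [BFM, Theorem 1.2].

Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$ for the eigenspace decomposition of $\theta$; we allow $\theta=\mathrm{id}$. For a $\theta$-stable subalgebra $\mathfrak a$ put
$$\mathfrak a[t]^{\pm\theta}=\{f\in\mathfrak a[t]\mid\theta f(t)=\pm f(-t)\}.$$

**Definition 1.1.** A *twisted Yangian* of $(\mathfrak g,\theta)$ is a subalgebra $\mathrm B\subset\mathrm Y$ such that $\Delta(\mathrm B)\subset\mathrm Y\otimes\mathrm B$ and $\operatorname{gr}\mathrm B=\mathrm U(\mathfrak g[t]^\theta)$. $\square$

The algebras of [O], [MR] and [GR] are of this kind once their centers are removed.

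**Theorem 1.2** ([L, Section 1.3]). *Twisted Yangians of $(\mathfrak g,\theta)$ exist and are all isomorphic. If $\theta\ne\mathrm{id}$, they are exactly the subalgebras generated by $\mathfrak k$ and the elements*
$$b(y)=J(y)+\tfrac14[y,C_{\mathfrak k}]+ay+[z,y],\qquad y\in\mathfrak p.\tag{1.5}$$
*Here $C_{\mathfrak k}$ is the Casimir element of $\mathfrak k$. The parameters $a\in\mathbb C$ and $z$ in the center of $\mathfrak k$ are determined by the subalgebra.* $\square$

In [L] this is stated for right coideals; the automorphism $J\mapsto-J$ exchanges the two sides. From now on $\mathrm B$ is a twisted Yangian with $z=0$. Formula (1.1) gives
$$\Delta b(y)=b(y)\otimes1+1\otimes b(y)+[y\otimes1,\Omega_{\mathfrak k}].\tag{1.6}$$

After conjugation we may assume that $\theta$ preserves $\mathfrak h$ and the set of positive roots. It then induces a permutation $\tau$ of $I$, and $\mathfrak t=\mathfrak h\cap\mathfrak k$ is a Cartan subalgebra of $\mathfrak k$. The restrictions $\bar\alpha_i=(\alpha_i+\alpha_{\tau i})/2$, one for each orbit of $\tau$, form a basis of $\mathfrak t^*$. The roots of $\mathfrak k$ inherit a notion of positivity, and $\rho_{\mathfrak k}$ denotes half the sum of the positive ones.

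A node $i$ is *complex* if $\tau i\ne i$. Otherwise it is *compact* or *noncompact*, according as $x^+_{i,0}$ lies in $\mathfrak k$ or in $\mathfrak p$. For a compact or complex node, $\bar\alpha_i$ is a simple root of $\mathfrak k$.

The nodes $i$ and $\tau i$ can be adjacent only for the pair $(\mathfrak{sl}_{2n+1},\mathfrak{so}_{2n+1})$. By Theorem 1.2 the answer for that pair is [M1, Corollary 6.8], and we exclude it in what follows.

Put
$$\phi_x=\frac{u+x}{u-x},\qquad\text{so that}\qquad\phi_x\phi_{-x}=1,\qquad[u^2-x^2]_d=\phi_{x+d/2}/\phi_{x-d/2}.$$
Let $\mathcal M_d$ be the set of all $[P]_d$ with $P$ monic and even, and let $\mathcal N_d=\bigcup_x\phi_x\mathcal M_d$. Note that $\phi_{x+kd}/\phi_x\in\mathcal M_d$ for $k\in\mathbb Z_+$.

Write $f\in\mathcal N_d$ as $[P]_d\,\phi_{\delta-d/2}$. If $P(\delta)=0$, the *reduction*
$$(P,\delta)\mapsto\bigl(P/(u^2-\delta^2),\ \delta+d\bigr)\tag{1.7}$$
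does not change $f$. Repeating it, we reach a pair with $P(\delta)\ne0$, and this *reduced pair* is unique [M1, Theorem 5.4]. We denote its second entry by $\langle f\rangle_d$. Thus
$$f\in\phi_x\mathcal M_d\quad\Longrightarrow\quad\langle f\rangle_d\in x+d/2+d\,\mathbb Z_+.\tag{1.8}$$

Now let $\mathfrak g=\mathfrak{sl}_2$ with $(\alpha,\alpha)=2d$. After replacing $u$ by $u/d$, identify the Hopf algebra $\mathrm Y(\mathfrak{sl}_2)$ with the subalgebra of $\mathrm Y(\mathfrak{gl}_2)$ used in [M1]. Then $\xi(u)$ acts on highest vectors as $t_{-1,-1}(u)t_{11}(u)^{-1}$; see [M3, Section 3.1]. We use three models, each satisfying the conditions of Definition 1.1.

- The *compact model* is $\mathrm{SY}^-(2)$, for $\theta=\mathrm{id}$.
- The *noncompact model* is $\mathrm{SY}^+(2)$, for $\mathfrak k=\mathfrak h$.
- The *complex model* is $(1\otimes\sigma)\Delta(\mathrm Y(\mathfrak{sl}_2))\subset\mathrm Y(\mathfrak{sl}_2)^{\otimes2}$, for the flip of $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$. Here $\sigma$ is the automorphism $T(u)\mapsto T^t(-u)$ with the symplectic transposition. It reverses the coproduct and induces $xt^r\mapsto(-1)^rxt^r$.

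In the first two models, $\pi$ takes $s_{11}(-u)s_{11}(u)^{-1}$ to $\xi(u)/\xi(-u)$. In the third, it takes the image of $\xi(u)$ to $\xi_1(u)/\xi_2(-u)$. The eigenvalue of this series on a highest vector will be called the weight of the module.

Let $\dot s$ be the standard inner automorphism representing the reflection of $\mathfrak{sl}_2$. It preserves $\mathrm{SY}^+(2)$, and there it agrees with [M1, (5.15)] up to the signs of the off-diagonal generators.

**Proposition 1.3** ([M1]). *Let $U$ be an irreducible highest weight module of weight $\mu$ over one of the models.*

(i) *In the compact case, $\dim U<\infty$ if and only if $\mu\in\mathcal M_d$. In the complex case, $\dim U<\infty$ if and only if $\mu=[P]_d$ with $P$ monic.*

(ii) *In the noncompact case, $\dim U<\infty$ if and only if $\mu\phi_{-d/2}\in\mathcal N_d$. If $(P,\delta)$ is the reduced pair of this series, then the twist of $U$ by $\dot s$ has reduced pair $(P,-\delta)$.*

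(iii) *In all three cases, $\dim U=1$ if the polynomial is $1$.*

These are Theorems 2.8, 4.4, 5.4 and Proposition 5.8 of [M1]. We have moved the center of symmetry of the polynomials to $0$, and for $d=1$ our $\delta$ is $\gamma+\frac12$ in the notation used there. In particular, $\mathrm{SY}^+(2)$ has a character $\chi_c$ with $\chi_c(\xi_0)=c$, of weight $\phi_{c-d/2}\phi_{d/2}$. The homomorphism
$$\Phi_c=(1\otimes\chi_c)\Delta:\ \mathrm{SY}^+(2)\to\mathrm Y(\mathfrak{sl}_2)$$
is injective, as one sees on symbols.

## 2. Subquotients of rank one

Let $O\subset I$ be empty or an orbit of $\tau$. Let $\mathfrak l=\mathfrak s\oplus\mathfrak z$ be the corresponding Levi subalgebra, with semisimple part $\mathfrak s$ and center $\mathfrak z$. Grade $\mathrm Y=\bigoplus_k\mathrm Y[k]$ by giving $x^\pm_{j,r}$ degree $\pm1$ for $j\notin O$, and all other generators degree $0$. This *$O$-grading* is defined by an element of $\mathfrak t$, so $\mathrm B$ is a graded subalgebra.

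Let $\mathrm Y_O$ be generated by $\mathrm Y^0$ and the $x^\pm_{i,r}$ with $i\in O$. The triangular decomposition gives
$$\mathrm Y[0]=\mathrm Y_O\oplus N,\qquad N=\sum_{k>0}\mathrm Y[-k]\mathrm Y[k].$$
Since $N$ is an ideal of $\mathrm Y[0]$, the projection $\pi_O:\mathrm Y[0]\to\mathrm Y_O$ is a homomorphism of filtered algebras. For $O=\varnothing$ it is the restriction of $\pi$.

For $y\in\mathrm Y[0]$, take the component of bidegree $(0,0)$ of $\Delta y$ and apply $\pi_O\otimes\pi_O$. This is a homomorphism vanishing on $N$, because a product that passes through a nonzero bidegree acquires a factor in $N$. It therefore equals $\Delta_O\pi_O$ for a coproduct $\Delta_O$ on $\mathrm Y_O$. By (1.2), $\Delta_O$ restricts to the usual coproduct of the subalgebra $\mathrm Y(\mathfrak s)$.

**Proposition 2.1.** *The algebra $\mathrm B_O=\pi_O(\mathrm B[0])$ is a left coideal of $\mathrm Y_O$, and $\operatorname{gr}\mathrm B_O=\mathrm U(\mathfrak l[t]^\theta)$. The kernel of $\pi_O$ on $\mathrm B[0]$ is $\sum_{k>0}\mathrm B[-k]\mathrm B[k]$.*

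*Proof.* The coideal property is inherited from $\mathrm B$. Lift a homogeneous weight basis of $\mathfrak g[t]^\theta$ to weight vectors in $\mathrm B$, and order the lifts by increasing $O$-degree. Ordered monomials in the lifts form a basis of $\mathrm B$.

A monomial of $O$-degree $0$ either lies in $\sum_{k>0}\mathrm B[-k]\mathrm B[k]$ or involves only lifts of elements of $\mathfrak l[t]^\theta$. The projection $\pi_O$ kills monomials of the first kind. It preserves the symbols of those of the second kind, and these symbols form a basis of $\mathrm U(\mathfrak l[t]^\theta)$. $\square$

For the rest of this section $O$ is an orbit. With $\partial=d/du$, define
$$G_{ij}=\frac{\sinh\bigl((\alpha_i,\alpha_j)\partial/2\bigr)}{\sinh(d_i\partial)},\qquad\zeta_j(u)=\eta_j(u)-\sum_{i\in O}G_{ij}\,\eta_i(u)\quad(j\notin O).\tag{2.1}$$
The operator $G_{ij}$ is an even power series in $\partial$, and it is invertible when $a_{ij}\ne0$. Let $Z$ be the span of the coefficients of the $\zeta_j(u)$. By (1.4) it is central in $\mathrm Y_O$. Since $\operatorname{gr}Z=\mathfrak z[t]$, we have $\mathrm Y_O=\mathrm Y(\mathfrak s)\otimes\mathrm S(Z)$.

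**Lemma 2.2.** *The elements of $Z$ are primitive for $\Delta_O$.*

*Proof.* The invariants of the diagonal action of $\mathfrak s[t]$ on $\mathrm S(\mathfrak l[t])^{\otimes2}$ are $\mathrm S(\mathfrak z[t])^{\otimes2}$. Indeed, apply $xt^M$ with $M$ large to an invariant, and take the coefficients of the variables of degree at least $M$. This shows that its partial derivatives along $\mathfrak s[t]$ vanish. By symmetrization and induction on the filtration degree, the centralizer of $\Delta_O(\mathrm Y(\mathfrak s))$ is $\mathrm S(Z)^{\otimes2}$.

For $\zeta\in Z$, the element $\Delta_O\zeta-\zeta\otimes1-1\otimes\zeta$ lies in this centralizer, so it is fixed by $\pi\otimes\pi$. By (1.3) it is also killed by $\pi\otimes\pi$. $\square$

Put
$$R=\{y\in\mathrm Y_O\mid\Delta_Oy-1\otimes y\in\mathrm Y_O\otimes\mathrm B_O\}.$$
This space contains $\mathrm B_O$ and $Z$, and it is stable under $\operatorname{ad}(\mathfrak k\cap\mathfrak l)$.

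**Lemma 2.3** (cf. [L, Lemma 2.1]). $\operatorname{gr}R\subset\mathrm U(\mathfrak l[t]^\theta)\oplus\mathfrak l[t]^{-\theta}$.

*Proof.* Symmetrization is an isomorphism of coalgebras. It turns the symbol of $y\in R$ into a polynomial $f(p,q)$, where the variables $p$ come from $\mathfrak l[t]^{-\theta}$ and the variables $q$ from $\mathfrak l[t]^\theta$. The defining condition says that $f(p+p',q+q')-f(p',q')$ does not depend on $p'$. Hence the derivatives of $f$ in the variables $p$ are constant. $\square$

For a node with $\tau i=i$ put
$$\delta_i^\circ=\tfrac12(\rho_{\mathfrak k},\alpha_i).$$
Define $\mathrm A_O\subset\mathrm Y(\mathfrak s)$ as follows. If $O$ is compact or complex, it is the corresponding model; in the complex case the two copies of $\mathfrak{sl}_2$ are identified by $\theta$. If $O=\{i\}$ is noncompact, it is $\Phi_{\delta_i^\circ}(\mathrm{SY}^+(2))$.

**Lemma 2.4.** *The algebra $\mathrm B_O$ contains a shift of $\mathrm A_O$.*

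*Proof.* Suppose first that $O$ is compact or complex, and put $r=2$ or $r=1$ respectively. Then $\mathfrak s^\theta\simeq\mathfrak{sl}_2$. The Lie algebra $\mathfrak s[t]^\theta$ is generated by $\mathfrak s^\theta$ and its component of degree $r$, which is a copy of the adjoint representation.

Let $xt^r$ be a highest vector of this component. Lift it to an $\mathfrak s^\theta$-highest vector $y\in\mathrm A_O$ of the same weight, and let $y_a$ be the shift of $y$ by $a$. Since $F_{r-1}\mathrm A_O=\mathrm U(\mathfrak s^\theta)$, we have
$$\Delta_Oy_a-y_a\otimes1-1\otimes y_a\in\mathrm Y_O\otimes\mathrm U(\mathfrak s^\theta).$$
So $y_a\in R$. Its class in $R/\mathrm B_O$ has degree less than $r$, because $xt^r\in\operatorname{gr}\mathrm B_O$.

By Lemma 2.3, $\operatorname{gr}(R/\mathrm B_O)$ embeds equivariantly in $\mathfrak l[t]^{-\theta}$. In degrees less than $r$ the latter contains the adjoint representation exactly once, with highest vector $xt^{r-1}$. But $y_a-y$ has leading term $ra\,xt^{r-1}$. Thus $y_a\in\mathrm B_O$ for a suitable $a$, and the claim follows.

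Now let $O=\{i\}$ be noncompact. Put $x^\pm=x^\pm_{i,0}$, and let $J_{\mathfrak s}$ be the map $J$ of $\mathrm Y(\mathfrak s)$. For $x\in\mathfrak s$, the difference $\pi_OJ(x)-J_{\mathfrak s}(x)$ lies in $\mathrm U(\mathfrak l)$ and is primitive by (1.1). By equivariance it is a fixed multiple of $x$.

Every positive root of $\mathfrak k$ has positive $O$-degree, so $\pi_OC_{\mathfrak k}=C_{\mathfrak t}+2\rho_{\mathfrak k}$. Therefore, for some constant $a'$,
$$\pi_Ob(x^\pm)=J_{\mathfrak s}(x^\pm)+\tfrac14[x^\pm,C_{\mathfrak t\cap\mathfrak s}]+(a'\mp\delta_i^\circ)\,x^\pm.\tag{2.2}$$
By Theorem 1.2, $\mathrm{SY}^+(2)$ is generated by $\xi_0$ and two elements of the form (1.5). Its parameter $z$ is zero, since it is stable under $\dot s$. By (1.6), $\Phi_c$ adds $\mp cx^\pm$ to these two elements. So $\xi_{i,0}$ and the elements (2.2) generate a shift of $\Phi_{\delta_i^\circ}(\mathrm{SY}^+(2))$. $\square$

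**Proposition 2.5.** *After one shift is applied to $\mathrm B$, the following hold.*

(i) *$\mathrm B_\varnothing$ is generated by the coefficients of the series $\xi_i(u)/\xi_{\tau i}(-u)$, $i\in I$.*

(ii) *For every orbit $O$ we have $\mathrm B_O=\mathrm A_O\otimes\mathrm S(Z^\theta)$, where $Z^\theta$ is spanned by the coefficients of $\zeta_j(u)-\zeta_{\tau j}(-u)$, $j\notin O$.*

*Proof.* We first show that
$$\operatorname{gr}(Z\cap\mathrm B_O)=\mathfrak z[t]^\theta.\tag{2.3}$$
Let $\zeta\in Z$ have degree $r$ and symbol in $\mathfrak z[t]^\theta$. Choose $y$ of least degree in $\zeta+F_{r-1}Z+\mathrm B_O\subset R$. This degree is less than $r$.

Suppose $y\ne0$. By Lemma 2.3 we may arrange that its symbol $\bar y$ is a nonzero element of $\mathfrak s[t]^{-\theta}$. Since $Z$ is central, $[y,\mathrm B_O]\subset\mathrm B_O$. Hence
$$[\bar y,\mathfrak s[t]^\theta]\subset\mathfrak s[t]^{-\theta}\cap\operatorname{gr}\mathrm B_O=0.$$
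This is impossible, because evaluation at $t=1$ maps $\mathfrak s[t]^\theta$ onto $\mathfrak s$. So $y=0$, which proves (2.3).

Let $H_O$ be the span of the coefficients of $\eta_i(u)$ for $i\in O$, so that $\mathrm Y^0=\mathrm S(\bigoplus_OH_O)$. Let $E_O(c)\subset H_O$ be the span of the coefficients of
$$\eta_i(c+u)-\eta_{\tau i}(c-u),\qquad i\in O.$$
This subspace determines $c$, as one sees from its elements of degree at most $2$.

By Lemma 2.4, $\mathrm B_\varnothing$ contains $E_O(c_O)$, where $c_O$ records the shift found there. (By (1.3), the map $\Phi_c$ only multiplies $\xi(u)/\xi(-u)$ by a scalar series.) Comparing symbols gives $\mathrm B_\varnothing=\mathrm S(\bigoplus_OE_O(c_O))$.

Write $c_j=c_O$ for $j\in O$. We have $Z\cap\mathrm B_O\subset\bigoplus_{O'}E_{O'}(c_{O'})$. Projection along $H_O$ is injective on $Z$ and takes $\zeta_j$ to $\eta_j$. By (2.3) it maps $Z\cap\mathrm B_O$ onto $\bigoplus_{O'\ne O}E_{O'}(c_{O'})$. So $Z\cap\mathrm B_O$ is spanned by the coefficients of $\zeta_j(c_j+u)-\zeta_{\tau j}(c_j-u)$. Taking components in $H_O$, we find that the coefficients of
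$$\sum_{i\in O}G_{ij}\bigl(\eta_i(c_j+u)-\eta_{\tau i}(c_j-u)\bigr)$$
lie in $E_O(c_O)$. If $j$ has exactly one neighbor in $O$, this forces $c_j=c_O$.

Given two adjacent orbits, one of them contains a node with exactly one neighbor in the other, since the Dynkin diagram has no cycles. The diagram is connected, so all $c_O$ are equal, and one shift makes them zero. This proves (i), and (ii) follows by comparing symbols. $\square$

We call $\mathrm B$ *normalized* if Proposition 2.5 holds without a further shift, and we assume this from now on. By the proof, it is enough that $\mathrm B_O\supset\mathrm A_O$ for one orbit $O$.

## 3. Highest weight representations

By Proposition 2.5, the characters of $\mathrm B_\varnothing$ are the families $\mu=(\mu_i(u))_{i\in I}$ of series in $1+u^{-1}\mathbb C[[u^{-1}]]$ with $\mu_i(u)\mu_{\tau i}(-u)=1$.

**Definition 3.1.** Use the $\varnothing$-grading. A nonzero vector $v$ in a $\mathrm B$-module is a *highest vector* with character $\mu$ if $\mathrm B[k]v=0$ for $k>0$, and $bv=\mu(\pi b)v$ for $b\in\mathrm B[0]$. Its *highest weight* is the family $\nu$ given by
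$$\nu_i=\kappa_i\mu_i,\qquad\kappa_i=\begin{cases}\phi_{\delta_i^\circ-d_i/2}&\text{if }\tau i=i,\\1&\text{if }\tau i\ne i.\end{cases}\qquad\square$$

For a compact node we have $\delta_i^\circ=d_i/2$, so $\kappa_i=1$. The $\mathfrak t$-weight $\lambda$ of $v$ is determined by
$$\mu_i(u)=1+2(\lambda,\alpha_i)u^{-1}+\cdots.\tag{3.1}$$

By Proposition 2.1, the universal module generated by such a vector has one-dimensional top component. Its submodules are graded, so it has a unique irreducible quotient $V(\nu)$. The $\mathfrak t$-weights of $V(\nu)$ lie in $\lambda-\sum_i\mathbb Z_+\bar\alpha_i$.

Call $\nu_i$ *admissible* if

- $\nu_i\in\mathcal M_{d_i}$, for a compact node;
- $\nu_i\in\mathcal N_{d_i}$, for a noncompact node;
- $\nu_i=[P]_{d_i}$ with $P$ monic, for a complex node.

Call a family $(P_i)_{i\in I}$ of monic polynomials *symmetric* if $P_{\tau i}(u)=\pm P_i(-u)$ for all $i$, and $P_i$ is even when $\tau i=i$.

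**Proposition 3.2.** (i) *Each finite-dimensional irreducible $\mathrm B$-module is isomorphic to $V(\nu)$ for a unique $\nu$.*

(ii) *If $\dim V(\nu)<\infty$ and $(P_i)$ is symmetric, then the irreducible module of highest weight $(\nu_i[P_i]_{d_i})$ is finite-dimensional.*

(iii) *If all $\nu_i$ are rational, then the $\mathfrak t$-weight spaces of $V(\nu)$ are finite-dimensional.*

(iv) *Let $O$ be the orbit of $i$, and let $V^O$ be the top component of $V(\nu)$ for the $O$-grading. Then $V^O$ is an irreducible $\mathrm A_O$-module on which $Z^\theta$ acts by scalars. It is finite-dimensional if and only if $\nu_i$ is admissible. It is one-dimensional if, in addition, the polynomial of $\nu_i$ is $1$.*

*Proof.* In a finite-dimensional irreducible module the sum of the $\mathfrak t$-weight spaces is a nonzero submodule, so the module is graded. The top component of any irreducible graded module is irreducible over $\mathrm B[0]$. By Proposition 2.1 the action on it factors through $\mathrm B_O$. For $O=\varnothing$ this algebra is commutative, which gives (i).

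For an orbit $O$, the same observation and Proposition 2.5 give the first assertion of (iv). The rest of (iv) is Proposition 1.3. Indeed, in the noncompact case, pulling back along $\Phi_{\delta_i^\circ}$ turns the weight $\mu_i$ into $\mu_i\phi_{\delta_i^\circ-d_i/2}\phi_{d_i/2}=\nu_i\phi_{d_i/2}$.

By (1.3), the tensor product of the highest vectors of $L(\Psi)$ and $V(\nu)$ is a highest vector. Its highest weight is $\nu_i(u)\Psi_i(u)/\Psi_{\tau i}(-u)$. For (ii), take $\Psi_i=[Q_i]_{d_i}$, where $P_i(u)=\pm Q_i(u)Q_{\tau i}(-u)$.

For (iii), write $\mu_i(u)=\Psi_i(u)/\Psi_{\tau i}(-u)$ with $\Psi$ rational. This is possible because, for $\tau i=i$, the function $\mu_i$ is a product of factors $\phi_x=(1+x/u)/(1-x/u)$. Then $V(\nu)$ is a subquotient of $L(\Psi)$, and each $\mathfrak t$-weight space of $L(\Psi)$ is a finite sum of $\mathfrak h$-weight spaces. $\square$

## 4. Reflections in noncompact roots

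Fix a noncompact node $i$, and put $d=d_i$ and $O=\{i\}$. Let $\dot s$ be the automorphism of $\mathrm Y$ given by the standard representative of $s_i$ in the group of $\mathfrak s$. Then $\mathrm B'=\dot s^{-1}(\mathrm B)$ is a twisted Yangian for $\theta'=\dot s^{-1}\theta\dot s$. We mark the objects attached to it with a prime.

The involution $\theta'$ induces the same permutation $\tau$. A fixed node $j$ changes its type exactly when $a_{ij}$ is odd. Since $\alpha_i$ is noncompact, $s_i$ takes the positive roots of $\mathfrak k'$ to the positive roots of $\mathfrak k$. Thus $\rho_{\mathfrak k'}=s_i\rho_{\mathfrak k}$.

Define
$$f_{ii}(x)=\frac1{\phi_{x-d/2}\,\phi_{x+d/2}},\qquad f_{ij}(x)=\prod_{k=1}^{\ell}\phi_{x+(k-\frac{\ell+1}2)d}\quad(j\ne i,\ \ell=-a_{ij}).\tag{4.1}$$
Then $f_{ij}(-x)=f_{ij}(x)^{-1}$ and $f_{ij}(0)=1$. Moreover,
$$\log f_{ii}(x)=-2\cosh(d\partial/2)\log\phi_x,\qquad\log f_{ij}(x)=\frac{\sinh(\ell d\partial/2)}{\sinh(d\partial/2)}\log\phi_x,$$
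and so
$$\log f_{ij}(x)=G_{ij}\log f_{ii}(x).\tag{4.2}$$

**Lemma 4.1.** *For all $j$ we have $\kappa'_j=\kappa_jf_{ij}(\delta_i^\circ)$.*

*Proof.* Put $c=\delta_i^\circ$, which changes sign on passing to $\theta'$. The cases $j=i$ and $\ell=0$ are immediate. For the others we use the equality $(\rho_{\mathfrak k},\beta)=(\beta,\beta)/2$ for simple roots $\beta$ of $\mathfrak k$.

If $j$ is complex, then $\bar\alpha_j$ is simple for both $\mathfrak k$ and $\mathfrak k'$. So $(\rho_{\mathfrak k},\alpha_j)=(s_i\rho_{\mathfrak k},\alpha_j)$. This forces $c=0$, and the claim holds.

If $\tau j=j$, write $\kappa_j=\phi_\gamma$ with $\gamma=\delta_j^\circ-d_j/2$. Then $\kappa'_j=\phi_{\gamma+\ell c}$. For odd $\ell$ we may exchange $\theta$ and $\theta'$ and assume that $j$ is compact, so that $\gamma=0$. There are four cases.

- If $\ell=1$, the claim reads $\phi_c=\phi_c$.
- If $\ell=2$ and $j$ is compact, then $j$ remains compact. So $\gamma=\gamma+2c=0$, and $c=0$.
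- If $\ell=2$ and $j$ is noncompact, then $\alpha_i+\alpha_j$ is simple for $\mathfrak k$. This gives $\gamma=-c-d/2$, and $\phi_\gamma\phi_{c+d/2}\phi_{c-d/2}=\phi_{\gamma+2c}$.
- If $\ell=3$, then $2\alpha_i+\alpha_j$ is simple for $\mathfrak k$. This gives $c=-d/2$, and $\phi_{c-d}\phi_c\phi_{c+d}=\phi_{3c}$. $\square$

**Proposition 4.2.** *The algebra $\mathrm B'$ is normalized. Suppose that $\nu_i$ is admissible, and put $\delta=\langle\nu_i\rangle_d$. Then the pull-back of $V(\nu)$ along $\dot s:\mathrm B'\to\mathrm B$ is the irreducible highest weight $\mathrm B'$-module with highest weight $r_i\nu$, where*
$$(r_i\nu)_j=\nu_j\,f_{ij}(\delta),\qquad j\in I.\tag{4.3}$$

*Proof.* The automorphism $\dot s$ preserves the $O$-grading and the subalgebra $\mathrm Y_O$, so it commutes with $\pi_O$. It fixes $Z$ pointwise and satisfies $\dot s\,\Phi_{-c}=\Phi_c\,\dot s$. Hence $\mathrm B'_O$ contains $\Phi_{-\delta_i^\circ}(\mathrm{SY}^+(2))=\mathrm A'_O$, and $\mathrm B'$ is normalized.

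The space $V^O$ is also the top component of the pull-back, and it is finite-dimensional. Let $v'$ be its highest vector for $\mathrm A'_O$. Consider the generators of $\mathrm B'$ used in the proof of Proposition 2.1. Each generator of positive weight either has positive $O$-degree or acts on $V^O$ through $\mathrm B'_O$. In both cases it kills $v'$. The generators of weight zero act on $v'$ through $\mathrm B'_\varnothing$. So $v'$ is a highest vector for $\mathrm B'$. Let $\mu'$ be its character and $\nu'$ its highest weight.

By Proposition 1.3(ii), $\nu_i'=\nu_i\,\phi_{-\delta-d/2}/\phi_{\delta-d/2}=\nu_if_{ii}(\delta)$. Therefore
$$\mu_i'/\mu_i=f_{ii}(\delta)/f_{ii}(\delta_i^\circ).$$
For $j\ne i$, the central series $\zeta_j(u)-\zeta_{\tau j}(-u)$ acts on $V^O$ by the same scalar before and after the pull-back. This means that
$$\log\mu_j-G_{ij}\log\mu_i=\log\mu'_j-G_{ij}\log\mu'_i.$$
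By (4.2) we get $\mu'_j/\mu_j=f_{ij}(\delta)/f_{ij}(\delta_i^\circ)$. Lemma 4.1 now gives (4.3). $\square$

## 5. Finite-dimensional irreducible representations

Up to an automorphism of $\mathfrak g$, an involution is determined by the isomorphism type of $\mathfrak k$ [H, Chapter X]. We choose representatives of three kinds.

**(I)** There is no noncompact node. This covers $\theta=\mathrm{id}$ and the pairs $(\mathfrak{sl}_{2n},\mathfrak{sp}_{2n})$, $(\mathfrak{so}_{2n},\mathfrak{so}_{2n-1})$ and $(E_6,F_4)$.

**(II)** We have $\tau=\mathrm{id}$, there is one noncompact node $p$, and $\alpha_p$ has coefficient $1$ in the highest root. This covers all pairs in which $\mathfrak k$ has a nonzero center.

**(III)** There is one noncompact node $p$, as in the following table. Here $p$ is given in Bourbaki's numbering, and $\tau\ne\mathrm{id}$ exactly in the rows of shape a. The last two columns are explained below.

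| $(\mathfrak g,\mathfrak k)$ | $p$ | shape | $m$ |
|---|---|---|---|
| $(\mathfrak{sl}_{2n},\mathfrak{so}_{2n})$, $n\ge2$ | $n$ | a | $1$ |
| $(\mathfrak{so}_{2n},\mathfrak{so}_{2p+1}\oplus\mathfrak{so}_{2n-2p-1})$ | $1\le p\le n-2$ | a | $n-p-1$ |
| $(\mathfrak{so}_{2n+1},\mathfrak{so}_{2p}\oplus\mathfrak{so}_{2n-2p+1})$ | $2\le p\le n-1$ | b | $n-p$ |
| $(\mathfrak{so}_{2n+1},\mathfrak{so}_{2n})$, $n\ge2$ | $n$ | c | $1$ |
| $(\mathfrak{sp}_{2n},\mathfrak{sp}_{2p}\oplus\mathfrak{sp}_{2n-2p})$ | $1\le p\le n-1$ | c | $n-p$ |
| $(\mathfrak{so}_{2n},\mathfrak{so}_{2p}\oplus\mathfrak{so}_{2n-2p})$ | $2\le p\le n-2$ | d | $n-p-1$ |
| $(E_6,C_4)$ | $4$ | a | $1$ |
| $(E_6,A_5A_1)$, $(E_7,D_6A_1)$, $(E_8,E_7A_1)$ | $4$ | d | $1$ |
| $(E_7,A_7)$, $(E_8,D_8)$ | $5$ | d | $2$ |
| $(F_4,C_3A_1)$ | $2$ | b | $1$ |
| $(F_4,B_4)$ | $3$ | c | $1$ |
| $(G_2,A_1A_1)$ | $2$ | g | $1$ |

In case (III) we relabel some of the nodes. The node $p$ gets the label $1$ and begins a simply laced chain $1,\dots,m$ of $\tau$-fixed nodes. The shape specifies further nodes attached to this chain, a *route* $(i_1,\dots,i_l)$, and a *test node* $q$.

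| shape | further nodes | route | $q$ |
|---|---|---|---|
| a | complex $m+1$ joined to $m$ | $1,\dots,m$ | $m+1$ |
| b | long $0$ joined to $1$; short $m+1$ joined to $m$ | $1,\dots,m,m+1,m,\dots,1$ | $0$ |
| c | long $m+1$ joined to $m$ by a double bond | $1,\dots,m$ | $m+1$ |
| d | $0$ joined to $1$; both $m+1,m+2$ joined to $m$ | $1,\dots,m,m+1,m+2,m,\dots,1$ | $0$ |
| g | short $2$ joined to $1$ | $1,2$ | $1$ |

We normalize the form so that $d_1=1$, except in shape g, where $d_1=3$. Let $\beta$ be the restriction to $\mathfrak t$ of $s_{i_1}\cdots s_{i_l}\alpha_q$. With $\Sigma=\alpha_1+\dots+\alpha_m$, the values of $\beta$ in the shapes a, b, c, d, g are respectively
$$\Sigma+\bar\alpha_{m+1},\quad\alpha_0+2\Sigma+2\alpha_{m+1},\quad2\Sigma+\alpha_{m+1},\quad\alpha_0+2\Sigma+\alpha_{m+1}+\alpha_{m+2},\quad2\alpha_1+3\alpha_2.\tag{5.1}$$

**Lemma 5.1.** *In case (III), reflect $\theta$ successively at $i_1,\dots,i_l$. Each of these nodes is noncompact when it is used, and at the end $q$ is compact or complex. The algebra $\mathfrak k$ is semisimple, and its simple roots are $\beta$ and the $\bar\alpha_j$ with $j\ne p$.*

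*Proof.* The roots $s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$ are supported on fixed nodes and contain $\alpha_p$ with coefficient $1$. So they are noncompact. In shape a the node $q$ is complex. In the other shapes $\beta$ contains $\alpha_p$ with coefficient $2$, so it is compact.

Each reflection matches the positive roots of the two fixed subalgebras. Hence $\beta$ is simple for $\mathfrak k$. Together with the $\bar\alpha_j$ for $j\ne p$, it gives $\dim\mathfrak t$ distinct simple roots. $\square$

The types of $\mathfrak k$ in the first table are read off from these simple roots. Comparison with Cartan's list shows that (I)–(III) exhaust the pairs under consideration.

**Lemma 5.2.** *In case (III), if all $\nu_i$ are admissible, then $\nu^*=r_{i_l}\cdots r_{i_1}\nu$ is defined.*

*Proof.* Let $\delta_k$ be the parameter used at the first visit to node $k$. For $k\ge2$ put $k'=\min(k-1,m)$. At that visit the series at node $k$ is $\nu_k\phi_{\delta_{k'}}$, which lies in $\mathcal N_{d_k}$. By (1.8),
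$$\delta_k\in\delta_{k'}+d_k/2+d_k\mathbb Z_+.\tag{5.2}$$
This settles shapes a, c and g.

In shapes b and d, the series at a node $k\le m$ lies in $\phi_{\delta_k+1/2}^{-1}\mathcal M_1$ just after the first visit. Before the second visit it is multiplied by two factors $\phi_x\phi_y$. For $k<m$ one of them is $\phi_{\delta_{k+1}}$. For $k=m$, the pair $(x,y)$ is $(\delta_{m+1}+\frac14,\delta_{m+1}-\frac14)$ in shape b and $(\delta_{m+1},\delta_{m+2})$ in shape d.

By (5.2), in each case one of $x,y$ lies in $\delta_k+\frac12+\mathbb Z_+$. So the resulting series lies in $\mathcal N_1$. $\square$

We can now prove the main result.

**Theorem 5.3.** *In cases (I) and (II), the representation $V(\nu)$ is finite-dimensional if and only if all $\nu_i$ are admissible.*

*In case (III), it is finite-dimensional if and only if all $\nu_i$ are admissible and $\nu^*_q=[P]_{d_q}$ for a monic polynomial $P$, which is required to be even unless the shape is* a.

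*Proof.* Suppose that $\dim V(\nu)<\infty$. By Proposition 3.2(iv), all $\nu_i$ are admissible. In case (III), Proposition 4.2 shows that the successive pull-backs of $V(\nu)$ end with a finite-dimensional irreducible module of highest weight $\nu^*$. So $\nu_q^*$ is admissible for the last involution. By Lemma 5.1 this is the stated condition.

Conversely, assume the conditions, and write $V=V(\nu)$ with highest vector $v$.

*Case (II).* By Proposition 3.2(ii), we may assume that $\nu_j=1$ for $j\ne p$ and $\nu_p=\phi_x$. Then every $V^O$ is one-dimensional. So each element of $\mathrm B$ of weight $-\alpha_j$, $j\in I$, kills $v$.

Every root contains $\alpha_p$ with coefficient at most $1$ in absolute value. Hence the negative nilpotent part of $\mathfrak g[t]^\theta$ is generated by its components of weights $-\alpha_j$. We may therefore choose all generators of $\mathrm B$ of negative weight to be iterated commutators of elements of these weights. They all kill $v$, and so $V=\mathbb Cv$.

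*Cases (I) and (III).* Here $\mathfrak k$ is semisimple. Let $\gamma$ be one of its simple roots, with root vectors $e_{\pm\gamma}$. We claim that $e_{-\gamma}$ is nilpotent on some nonzero vector of $V$.

If $\gamma=\bar\alpha_j$, then $e_{-\gamma}$ preserves the top component $V^O$ for the orbit of $j$. This component is finite-dimensional by Proposition 3.2(iv), so the claim holds. If $\gamma=\beta$, apply the same argument at the node $q$ to the module of highest weight $\nu^*$. By Proposition 4.2 this module has the same underlying space as $V$. Its root vector for $-\bar\alpha_q$ acts as a nonzero multiple of $e_{-\beta}$. This proves the claim.

The operator $\operatorname{ad}e_{-\gamma}$ is locally nilpotent on $\mathrm B$. So the vectors on which $e_{-\gamma}$ is nilpotent form a submodule, which must be all of $V$. The operator $e_\gamma$ is locally nilpotent because it raises weights. Hence the weights of $V$ are integral for $\mathfrak k$, and their set is invariant under the Weyl group of $\mathfrak k$.

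Let $h\in\mathfrak t$ satisfy $\alpha_i(h)=1$ for all $i$. A dominant weight of a semisimple Lie algebra is a nonnegative combination of its simple roots. So a dominant weight $\lambda-\sum_ik_i\bar\alpha_i$ of $V$ is nonnegative on $h$, which gives $\sum_ik_i\le\lambda(h)$. Thus $V$ has finitely many weights. The $\nu_i$ are rational, so the weight spaces are finite-dimensional by Proposition 3.2(iii). $\square$

When all $\nu_i$ are admissible, there is a unique way to write
$$\nu_j=[P_j]_{d_j}\quad(j\ne p),\qquad\nu_p=[P_p]_{d_p}\,\phi_{\delta-d_p/2},\qquad P_p(\delta)\ne0.\tag{5.3}$$
In case (I) only the first formula is present.

**Corollary 5.4.** *The isomorphism classes of finite-dimensional irreducible representations of $\mathrm B$ correspond bijectively, through (5.3), to the following data.*

- *In case (I): a symmetric family $(P_i)$.*
- *In case (II): a symmetric family $(P_i)$ and a number $\delta\in\mathbb C$ with $P_p(\delta)\ne0$.*
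- *In case (III): data as in case (II) that satisfy the condition on $\nu_q^*$ in Theorem 5.3.* $\square$

## 6. Explicit form of the extra condition

We work in case (III), with the labels of Section 5 and with $\nu$ given by (5.3). Put $\delta^\circ=\delta_p^\circ$. The equality $(\rho_{\mathfrak k},\beta)=(\beta,\beta)/2$ and (5.1) give the values of $\delta^\circ$ in the table below, which also defines a step $\varepsilon$.

| shape | a | b | c | d | g |
|---|---|---|---|---|---|
| $\delta^\circ$ | $(1-m)/2$ | $(1-2m)/4$ | $(1-m)/2$ | $-m/2$ | $0$ |
| $\varepsilon$ | $1/2$ | $1/2$ | $1$ | $1/2$ | $3/2$ |

We shall use two elementary facts about a quotient $G$ of monic polynomials. It is determined by $[G]_d$, and
$$[G]_d=1+d\,(\deg G)\,u^{-1}+\cdots.\tag{6.1}$$

Shapes a and c include all pairs of type CII and all orthogonal pairs of unequal rank not covered by case (I). Here the answer is the existence of a chain of zeros.

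**Proposition 6.1.** *Let the shape be* a *or* c, *and put $D=\delta^\circ-\delta$. Then $\dim V(\nu)<\infty$ if and only if $D\in\varepsilon\mathbb Z$ and, when $D>0$, there are nodes*
$$2\le k_1\le k_2\le\dots\le k_{\lceil D\rceil}\le m+1$$
*such that, for every $s$, the polynomial $P_{k_s}$ vanishes at both points $\pm\bigl(\delta+s-1+\frac{k_s-1}2\bigr)$.*

*Proof.* Let $n$ be the total number of reductions (1.7) made at the nodes $2,\dots,m$. Then $\delta_m=n-D$. The series $\nu^*_{m+1}$ equals $[P_{m+1}]_1\phi_{\delta_m}$ in shape a, and $[P_{m+1}]_2\,\phi_{\delta_m-1/2}\phi_{\delta_m+1/2}$ in shape c. By (6.1), its admissibility forces $\delta_m\in\varepsilon\mathbb Z$. Assume this.

For $2x\in\mathbb Z_+$, let $g_x$ be the monic polynomial with simple zeros $-x+\frac12,-x+\frac32,\dots,x-\frac12$, and put $g_{-x}=1/g_x$. Then $[g_x]_1=\phi_x$ and $[g_x]_2=\phi_{x-1/2}\phi_{x+1/2}$. So the condition of Theorem 5.3 says that $P_{m+1}g_{\delta_m}$ is a polynomial. This is automatic if $n\ge D$. Otherwise it is the stated vanishing with $k_s=m+1$ for $n<s\le\lceil D\rceil$.

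If the $s$-th reduction is made at node $k$, it removes the zeros $\pm(\delta+s-1+\frac{k-1}2)$ of $P_k$. For $s\le\lceil D\rceil$ and $k\le m$, the number in parentheses is negative. So these pairs are distinct for different $s$ at a fixed node, and multiplicities play no role. The reductions therefore select $k_1$ as small as possible, then $k_2\ge k_1$ as small as possible, and so on, among the nodes $2,\dots,m$.

If the condition of Theorem 5.3 holds, these choices, completed by $k_s=m+1$, give a chain. Conversely, given any chain, induction on $s$ shows that whenever $k_s\le m$ the $s$-th reduction is made no later than at $k_s$. Hence $k_s=m+1$ for all $s>n$, and the condition holds. $\square$

*Remark 6.2.* For $(\mathfrak{sl}_{2n},\mathfrak{so}_{2n})$ the condition says that $2\delta\in\mathbb Z$ and $P_2g_\delta$ is a polynomial. This recovers [M1, Theorem 5.9]. Its four alternatives correspond to $\delta\in\mathbb Z_+$, $\delta\in\frac12+\mathbb Z_+$, $\delta\in-\mathbb Z_+$ and $\delta\in-\frac12-\mathbb Z_+$. $\square$

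In the remaining shapes the condition is a finite recursion on the zeros of the polynomials. As in Lemma 5.2, put $\delta_1=\delta$ and
$$\delta_k=\langle\nu_k\phi_{\delta_{k'}}\rangle_{d_k},\qquad k'=\min(k-1,m),$$
for the nodes $k\ge2$ on the route. In shapes b and d put $\delta_0=0$, put $x_k=\delta_k$ for $k\le m$, and set
$$(x_{m+1},y_{m+1})=\begin{cases}(\delta_{m+1}+\frac14,\ \delta_{m+1}-\frac14)&\text{in shape b},\\(\delta_{m+1},\ \delta_{m+2})&\text{in shape d}.\end{cases}$$
Then define, for $k=m,\dots,1$,
$$y_k=\Bigl\langle\nu_k\,\frac{\phi_{\delta_{k-1}}\,\phi_{x_{k+1}}\,\phi_{y_{k+1}}}{\phi_{\delta_k-1/2}\,\phi_{\delta_k+1/2}}\Bigr\rangle_1.\tag{6.2}$$

**Proposition 6.3.** (i) *In shapes* b *and* d, *$\dim V(\nu)<\infty$ if and only if $M=-\delta-y_1$ is an integer and, when $M>0$, the polynomial $P_0$ is divisible by*
$$\prod_{s=0}^{M-1}\bigl(u^2-(\delta+s+\tfrac12)^2\bigr).$$

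(ii) *In shape* g, *$\dim V(\nu)<\infty$ if and only if*
$$[P_1]_3\,\frac{\phi_{\delta_2-1}\,\phi_{\delta_2}\,\phi_{\delta_2+1}}{\phi_{\delta+3/2}}\in\mathcal M_3.$$

*Proof.* In shapes b and d, formula (4.3) shows that $y_k$ is the parameter used at the second visit to $k$. Hence $\nu_0^*=[P_0]_1\,\phi_\delta/\phi_{\delta+M}$. If this lies in $\mathcal M_1$, then $M\in\mathbb Z$ by (6.1).

For an integer $M\le0$, the quotient $\phi_\delta/\phi_{\delta+M}$ lies in $\mathcal M_1$. For an integer $M>0$, it equals $[G]_1^{-1}$, where $G$ is the product in (i). This proves (i). The series in (ii) is $\nu_1^*$, again by (4.3). $\square$

**Corollary 6.4.** *If $\dim V(\nu)<\infty$, then $\delta\in\delta^\circ+\varepsilon\mathbb Z$. If $\delta\in\delta^\circ+\varepsilon\mathbb Z_+$, then $\dim V(\nu)<\infty$ for every symmetric family $(P_i)$. When all $P_i$ equal $1$, the condition $\delta\in\delta^\circ+\varepsilon\mathbb Z_+$ is also necessary.*

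*Proof.* By (3.1) and (5.1),
$$(\lambda,\beta^\vee)=(\lambda_P,\beta^\vee)+(\delta-\delta^\circ)/\varepsilon,$$
where $\lambda_P$ is the restriction to $\mathfrak t$ of the highest weight of a finite-dimensional $\mathrm Y$-module. If all $P_i$ equal $1$, then $\lambda_P=0$. Since $(\lambda,\beta^\vee)\in\mathbb Z_+$ whenever $\dim V(\nu)<\infty$, the first and last assertions follow.

For the second assertion we may assume that all $P_i$ equal $1$, by Proposition 3.2(ii). Put $c=\delta-\delta^\circ$. Then $\nu_q^*$ equals $\phi_c$ in shape a, $\phi_{c-1/2}\phi_{c+1/2}$ in shapes c and g, and $\phi_\delta\phi_{\delta-2\delta^\circ}$ in shapes b and d. Each of these is admissible for $c\in\varepsilon\mathbb Z_+$. $\square$

*Remark 6.5.* Consider an orthogonal pair of shape b or d, and take all $P_i=1$ and $\delta=\delta^\circ+\frac12$. Then $\lambda$ is the highest weight of a spinor representation of $\mathfrak{so}_{2p}$, and Corollary 6.4 shows that $V(\nu)$ is finite-dimensional. The finite-dimensionality of modules of this kind is the obstacle named in the introduction of [GRW2]. Some explicit operator-valued solutions of the reflection equation for orthogonal pairs were found in [PPV]. $\square$
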